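\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}

\title{The ODE blow-up rate for semilinear wave equations\\ at and above the conformal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hamza and Zaag proved that solutions of the conformal focusing wave equation with lower order perturbations blow up at the ODE rate at non-characteristic points. We obtain this rate beyond the conformal exponent. For every Sobolev-subcritical exponent, the sharp upper bound holds uniformly in space at the first blow-up time. It also holds at every non-characteristic point where the blow-up graph is differentiable, hence at almost every such point, and at every point whose non-characteristic slope is below an explicit threshold. The threshold equals $1$ up to and including the conformal exponent. The nonlinearity need only be regularly varying, and the constant in the asymptotic bound does not depend on the solution. At all remaining non-characteristic points we improve the known logarithmic decay of the local space-time energy to a power.
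\end{abstract}

\section{Introduction}

Let $N\ge2$, $p_c=1+\frac4{N-1}$ and $p_S=1+\frac4{N-2}$, with $p_S=\infty$ if $N=2$. We study real solutions of
\begin{equation}\label{eq}
\Box u:=u_{tt}-\Delta u=f(u)+g,
\end{equation}
where $f(u)$ behaves like $|u|^{p-1}u$, $1<p<p_S$, and $g$ is a lower order term. We write $z=(t,x)$, $\partial u=(u_t,\nabla u)$, $F(s)=\int_0^sf$, and
\[
\Gamma_\delta(R)=\{(t,x):\ \delta|x|<t<R\}.
\]
A blow-up solution of the Cauchy problem lives on a set $\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz. The point $x_0$ is \emph{non-characteristic with slope} $\delta\in(0,1)$ if this set contains $(T(x_0),x_0)-\Gamma_\delta(R)$ for some $R>0$.

For small $r>0$, let $A(r)$ be the large positive root of $F(A)=A^2/r^2$. It is comparable to $U(T-r)$, where $U$ is a positive solution of $U''=f(U)$ blowing up at time $T$. If $f(s)\sim|s|^{p-1}s$, then $A(r)\sim(p+1)^{1/(p-1)}r^{-2/(p-1)}$. For $z_0=(T_0,x_0)$ put
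\[
\cN_{z_0}(r)=\frac1{r^NA(r)^2}\int_{B(x_0,r)}\big(u^2+r^2|\partial u|^2\big)(T_0-r,x)\,dx .
\]
Blow-up has the \emph{ODE rate} at $z_0$ if $\cN_{z_0}(r)$ stays between two positive constants as $r\to0$. The lower bound is a standard consequence of the Cauchy theory (see Section~\ref{lower}). The problem is the upper bound.

\subsection{Previous results}

\emph{The range $p\le p_c$.} For the pure power, Merle and Zaag \cite{MZ1,MZ2,MZ3} proved the ODE rate at the first blow-up time and at all non-characteristic points, building on the Lyapunov functional of Antonini and Merle \cite{AM}. Hamza and Zaag allowed perturbations of size $1+|u|^q+|u_t|$ with $q<p$. They treated $p<p_c$ in \cite{HZ1} and $p=p_c$ in \cite[Theorem 1.2]{HZ2}, which is the theorem we improve. Hamza and Saidi \cite{HS1,HS2} and Hamza \cite{H1} reached perturbations of size $|u|^p\log^{-a}(2+u^2)$ with $a>1$.

For $f(u)=|u|^{p-1}u\log^a(2+u^2)$, the rate is known when $p<p_c$ \cite{HZ3}, and when $p=p_c$ and $a<0$ \cite{H2}. The case $p=p_c$, $a>0$ is left open in \cite{H2}. The constants in these upper bounds depend on the data.

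\medskip\noindent
\emph{The range $p_c<p<p_S$.} Here the ODE rate is conjectured in \cite{HZ5}. For the pure power, it would imply that
\[
I(r)=\int_{T_0-r}^{T_0-r/2}\int_{B(x_0,T_0-t)}|\partial u|^2\,dx\,dt
\]
is $O(r^{N-1-4/(p-1)})$, a positive power of $r$. At non-characteristic points, Killip, Stovall and Vi\c san \cite{KSV} proved $I(r)=O(1)$. Hamza and Zaag proved $I(r)=o(1)$ in \cite{HZ4}, and then $I(r)=O(|\log r|^{-q})$ for every $q$ in \cite{HZ5}. To our knowledge this is the best unconditional bound. Kaabi \cite{K} recently obtained the ODE rate under the assumption that the solution stays close to multiples of explicit profiles.

\subsection{New results}

We assume throughout that $1<p<p_S$ and:
\begin{itemize}
\item[(H1)] $f$ is continuous, $F(s)>0$ for large $|s|$, and
\[
\frac{sf(s)}{F(s)}\to p+1,\qquad \frac{F(-s)}{F(s)}\to1\qquad\text{as }|s|\to\infty;
\]
\item[(H2)] $g$ is measurable and $|g|\le M(1+|\partial u|+|F(u)|^{1/2})$.
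\end{itemize}
By Karamata's theorem, (H1) holds for continuous $f$ with $f(s)\sim|s|^{p-1}s\,\Phi(|s|)$, where $\Phi>0$ is slowly varying. This includes every perturbation $o(|s|^p)$ of the power, and every factor $\log^a(2+s^2)$ with $a\in\R$.

A \emph{solution} on an open set $\Omega\subset\R^{1+N}$ is a function $u\in H^1_{\rm loc}(\Omega)$ with $F(u)\in L^1_{\rm loc}(\Omega)$ which satisfies, in distributions, both \eqref{eq} and the local energy--momentum balance
\begin{equation}\label{balance}
\partial_t(u_t\,\partial_ju)-\nabla\cdot(\nabla u\,\partial_ju)
+\partial_j\big(\tfrac12|\nabla u|^2-\tfrac12u_t^2-F(u)\big)=g\,\partial_ju,
\qquad 0\le j\le N .
\end{equation}
Here $\partial_0=\partial_t$. Identity \eqref{balance} is \eqref{eq} multiplied by $\partial_ju$. It holds for regular solutions and passes to limits in the local energy norm, so it holds for the usual $H^1\times L^2$ solutions. The Lyapunov computations in the papers above rest on the same identity. In the statements of this section we also assume, as usual, that $(u,u_t)$ is locally continuous in time with values in $H^1\times L^2$.

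Define
\begin{equation}\label{constants}
\beta=\frac{2(p+1)}{p-1}-N,\qquad
c=\frac12-\frac1{p+1}=\frac1{N+\beta},\qquad
d=2\sqrt{c(1-c)}=\sqrt{1-\frac4{(p+1)^2}} .
\end{equation}
Thus $p<p_S$ means $\beta>0$, and $p\le p_c$ means $\beta\ge1$. With $\tau=\min\{\frac12,2c\}$, put
\begin{equation}\label{threshold}
w_*=\begin{cases}1,&\beta\ge1,\\[2pt] \dfrac{\tau\beta}{1-\beta+\tau\beta},&\beta<1,\end{cases}
\qquad\qquad
\delta_*=\delta_*(N,p)=\frac{w_*+d}{1+w_*d}.
\end{equation}
Then $\delta_*=1$ for $p\le p_c$, $\delta_*\to1$ as $p\downarrow p_c$, and always $\delta_*>d$. For example, when $N=3$ one has $\delta_*>0.94$ for all $3<p<5$.

\begin{theorem}\label{main}
Let $0<\delta<\delta_*(N,p)$, and let $L$ be a Lorentz boost, possibly the identity. There is $K=K(N,p,\delta,L)$ such that every solution defined on $z_0-L\Gamma_\delta(R)$, for some $R>0$, satisfies
\[
\limsup_{r\to0}\cN_{z_0}(r)\le K .
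\]
\end{theorem}

The constant $K$ is independent of $u$, $f$ and $g$. The time after which the bound holds does depend on them.

\begin{corollary}\label{cor}
Let $u$ be a solution on $\{0<t<T(x)\}$, with $T>0$ and $1$-Lipschitz, and let $z_0=(T(x_0),x_0)$.
\begin{itemize}
\item[(a)] If $p\le p_c$, then $\limsup_{r\to0}\cN_{z_0}(r)\le K(N,p,\delta)$ at every non-characteristic point with slope $\delta$. If $p_c<p<p_S$, the same holds whenever $\delta<\delta_*$.
\item[(b)] Let $1<p<p_S$. If $T(x)\ge T(x_0)+a\cdot(x-x_0)-o(|x-x_0|)$ for some $a\in\R^N$ with $|a|<1$, then $\limsup_{r\to0}\cN_{z_0}(r)\le K(N,p,|a|)$. This applies at every local minimum of $T$ and at every non-characteristic point where $T$ is differentiable. In particular it applies at almost every non-characteristic point.
\item[(c)] Let $1<p<p_S$ and $0<\bar T\le\inf T$. If $(u,u_t)$ is bounded in the uniformly local space $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$ on compact subintervals of $(0,\bar T)$, then
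\[
\limsup_{r\to0}\ \sup_{x\in\R^N}\cN_{(\bar T,x)}(r)\le K(N,p).
\]
\end{itemize}
\end{corollary}

At $p=p_c$, part (a) extends the rate of \cite[Theorem 1.2]{HZ2} to all nonlinearities satisfying (H1), with a constant independent of the solution. In particular it settles the case $a>0$ left open in \cite{H2}. For $p>p_c$, all three parts are new even for the pure power.

We do not prove the superconformal conjecture at every non-characteristic point. The points left out are points of non-differentiability of $T$ under which none of the cones of Theorem~\ref{main} fits. There we still improve \cite{HZ5} by a power.

\begin{theorem}\label{power}
Let $p_c<p<p_S$ and $0<\delta<1$. There is $\nu=\nu(N,p,\delta)>0$ such that every solution on $z_0-\Gamma_\delta(R)$ satisfies, for small $r_0>0$,
\[
\int_{T_0-r_0}^{T_0}\int_{B(x_0,T_0-t)}\frac{|\partial u|^2+|F(u)|}{(T_0-t)^{\nu}}\,dx\,dt<\infty .
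\]
In particular, $I(r)=o(r^\nu)$ at every non-characteristic point with slope $\delta$.
\end{theorem}

\subsection{Method}

The proof uses no Lyapunov functional. It has two steps.

First, we place the multiplier on the whole non-characteristic cone, rather than on the light cone. After a virial correction, the flux through a spacelike boundary has a good sign if the multiplier is not too far from the normal. This allows us to replace the scaling field by $t\partial_t+\kappa x\cdot\nabla$ with $\kappa<1$, whose bulk term is strictly coercive. We obtain the sharp bound for space-time averages (Section~\ref{cones}).

Second, we remove the time average. The Gagliardo--Nirenberg argument of Merle and Zaag does this only for $p\le p_c$. We instead apply the first step at interior points, in strongly boosted frames. Its leading constant is the same in every frame, and this forces the scale-invariant energy to be small at small scales. The potential energy can then be absorbed at each time (Section~\ref{interior}).

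Three ingredients are classical. Combining the energy and virial identities goes back to Levine \cite{L} and is used in \cite{AM,KSV}. High powers of cutoffs come from the test function method \cite{MP}. The maximal function argument is Hedberg's \cite{He}.

\section{Preliminaries}\label{prelim}

\subsection{Normalization and symmetries}

For $0<\eps\le(p-1)/2$, let $\cF_\eps$ be the set of $F\in C^1(\R)$ such that $F(0)=0$ and, for all $s\ne0$,
\[
0<F(-s)\le2F(s),\qquad |\mu(s)-(p+1)|\le\eps,\qquad\text{where }\mu(s)=\frac{sF'(s)}{F(s)} .
\]
We set $\mu(0)=p+1$. With $q=(p+3)/2>2$ we have $q\le\mu\le2p$, and therefore
\begin{equation}\label{super}
F(as)\ge a^qF(s)\qquad(a\ge1).
\end{equation}
Write
\[
e=e[u]=|\partial u|^2+F(u).
\]
An \emph{$(F,M)$-solution} is a solution with $f=F'$ and $|g|\le M(1+e^{1/2})$.

For any given $\eps$, we may assume that $u$ is an $(F,M)$-solution with $F\in\cF_\eps$. Indeed, by (H1) there is $s_0$ such that $|\mu-p-1|\le\min\{\eps,\frac14\}$ and $0<F(-s)\le\sqrt2F(s)$ for $|s|\ge s_0$. Redefine $\mu$ on $(-s_0,s_0)$ so that it is continuous, obeys the same bound, and equals $p+1$ for $|s|\le s_0/2$. Solve $s\tilde F'=\mu\tilde F$ inwards from $\pm s_0$. This gives $\tilde F\in\cF_\eps$ with $F-\tilde F\in C_c^1(\R)$. Move the bounded term $(F-\tilde F)'(u)$ into $g$. The chain rule preserves \eqref{balance}, and $A(r)$ is unchanged for small $r$.

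For $F\in\cF_\eps$, the function $A(r)$ is defined for all $r>0$. Put
\[
D(r)=F(A(r))=A(r)^2/r^2 .
\]
Logarithmic differentiation gives, with $\mu=\mu(A(r))$,
\begin{equation}\label{logder}
-\frac{rA'}{A}=\frac2{\mu-2}\in\Big[\frac1{p-1},\frac4{p-1}\Big],
\qquad
-\frac{rD'}{D}=\frac{2\mu}{\mu-2}=N+\beta+O_p(\eps).
\end{equation}
In particular $A$ and $D$ are decreasing, and they take comparable values at comparable arguments.

Let $u$ be an $(F,M)$-solution. For a boost $L$, the function $u(z_0\pm Lz)$ is an $(F,C_LM)$-solution. If $D(r)\ge1$, then
\begin{equation}\label{scale}
v(z)=\frac{u(rz)}{A(r)}\quad\text{is an $(F_r,Mr)$-solution, where }F_r(s)=\frac{F(A(r)s)}{D(r)} .
\end{equation}
Here $F_r\in\cF_\eps$, $F_r(1)=1$ and $e[v](z)=e[u](rz)/D(r)$.

\subsection{The multiplier identity}

Dots denote Euclidean products, and $\dv$ is the space-time divergence. For $\xi=(\xi_0,\xi')$ let $m(\xi)=|\xi'|^2-\xi_0^2$. To a vector field $Z$ we associate the quadratic form
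\[
P_Z(\xi)=\xi_0\,(\xi\cdot\partial_tZ)-\sum_{j=1}^N\xi_j\,(\xi\cdot\partial_jZ)+c\,(\dv Z)\,m(\xi).
\]
Given also a function $k$, put $h=k+\frac{\dv Z}{p+1}$ and
\begin{equation}\label{Q}
Q(Z,k)=P_Z(\partial u)-k\,m(\partial u)+\big[(p+1)k+(\mu(u)-p-1)h\big]F(u).
\end{equation}

\begin{lemma}
If $Z$ and $k$ are smooth and compactly supported in the domain of $u$, then
\begin{equation}\label{identity}
\int Q(Z,k)=\frac12\int u^2\,\Box h-\int g\,(Z\cdot\partial u+hu).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{balance} with the components of $Z$ gives
\[
\int\Big[P_Z(\partial u)+(\dv Z)\Big(\frac{m(\partial u)}{p+1}-F(u)\Big)\Big]=-\int g\,Z\cdot\partial u .
\]
Testing \eqref{eq} with $hu$ gives
\[
\int h\big[\mu(u)F(u)-m(\partial u)\big]=\frac12\int u^2\Box h-\int ghu .
\]
The second test is justified by truncating $u$ and using dominated convergence, since $uf(u)=\mu(u)F(u)\in L^1_{\rm loc}$. Add the two identities.
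\end{proof}

For a scalar function $\phi$ we have the product rule
\begin{equation}\label{product}
P_{\phi X}=\phi P_X+J_{\partial\phi,X},\qquad
J_{n,X}(\xi):=(n_0\xi_0-n'\cdot\xi')(X\cdot\xi)+c\,(n\cdot X)\,m(\xi).
\end{equation}

\begin{lemma}\label{flux}
Let $X=(1,a_1\omega)$ and $n=(1,-a_2\omega)$, where $|\omega|=1$ and $a_1,a_2\in(-1,1)$. If $a=\frac{a_2-a_1}{1-a_1a_2}$ satisfies $|a|<d$, then $J_{n,X}$ is positive definite.
\end{lemma}

\begin{proof}
The expression $J_{n,X}(\xi)$ is Lorentz invariant when $X$ is a vector and $n,\xi$ are covectors. In the rest frame of $X$ we have, up to positive factors, $X=(1,0)$ and $n=(1,-a\omega)$. The form becomes
\[
(1-c)\xi_0^2+a\,\xi_0\,\omega\cdot\xi'+c|\xi'|^2 .
\]
It is positive definite because $a^2<d^2=4c(1-c)$.
\end{proof}

\section{Space-time estimates in a cone}\label{cones}

In this section the vertex is the origin and time is reversed, so $t$ is the time left before blow-up. Fix $\delta\in(0,1)$. We treat two cases together:
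\[
\text{(I) }\ \delta<\delta_*\quad\text{(for Theorem \ref{main})},\qquad\qquad
\text{(II) }\ p>p_c\quad\text{(for Theorem \ref{power})}.
\]
All constants depend only on $N,p,\delta$ and the case considered.

Choose $w\in(0,\delta)$ such that
\begin{equation}\label{w}
\frac{\delta-w}{1-\delta w}<d,\qquad\text{and in case (I) also}\quad w<w_* .
\end{equation}
In case (II), take $w$ close to $\delta$. In case (I), take $w$ slightly below $\min\{\delta,w_*\}$; this works because $\delta<\delta_*$ is equivalent to $\frac{\delta-w_*}{1-\delta w_*}<d$. On the cone $\mathcal C=\{t>0,\ |x|\le t/\delta\}$ define
\[
\kappa=\delta w,\qquad y=x/t,\qquad Y=(t,\kappa x),\qquad \psi=\sqrt{t^2-\kappa|x|^2}.
\]
With $\lambda=\frac18\sqrt{1-w/\delta}$, we have on $\mathcal C$
\begin{equation}\label{psi}
\kappa|y|\le w,\qquad 8\lambda t\le\psi\le t .
\end{equation}

\begin{lemma}\label{multiplier}
There are $\rho\in(1,1/\delta)$ and a number $b$, with
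\[
0<b<\beta\ \text{ in case (I)},\qquad \beta<b<1\ \text{ in case (II)},
\]
for which the following holds. On $\mathcal C$ there are a smooth vector field $X$, homogeneous of degree $b$, and a smooth function $k>0$, homogeneous of degree $b-1$, such that:
\begin{itemize}
\item[(i)] $P_X-km$ is positive definite at every point of $\mathcal C$;
\item[(ii)] $n\cdot X>0$ and $J_{n,X}$ is positive definite, both for $n=\partial\psi$ on $\mathcal C$ and for $n=-\partial|y|$ on $\mathcal C\cap\{|y|\ge\rho\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We take $X=WY$, with a weight $W>0$ homogeneous of degree $b-1$.

Property (ii) does not depend on $W$. Write $y=|y|\omega$. Up to positive factors,
\[
X=(1,\kappa|y|\omega),\qquad \partial\psi=(1,-\kappa|y|\omega),\qquad -\partial|y|=(1,-\omega/|y|).
\]
For $n=\partial\psi$, Lemma~\ref{flux} applies with $a=0$. For $n=-\partial|y|$ at $|y|=1/\delta$, it applies with $a_1=w$ and $a_2=\delta$, by \eqref{w}. By continuity it applies for $\rho\le|y|\le1/\delta$, if $\rho$ is close to $1/\delta$. In both cases $n\cdot X$ is a positive multiple of $1-a_1a_2>0$.

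For (i), it suffices to prove that for all $\xi$,
\begin{equation}\label{alpha}
W^{-1}P_X(\xi)\ge\alpha_1\xi_0^2+\alpha_2m(\xi),
\end{equation}
where $\alpha_1,\alpha_2$ are smooth, positive and homogeneous of degree $0$. Indeed, take a constant $\alpha_0>0$ smaller than both $\min\alpha_1$ and $\min\alpha_2$, and put $k=W(\alpha_2-\alpha_0)$. Then
\[
P_X-km\ge W\big[(\alpha_1-\alpha_0)\xi_0^2+\alpha_0|\xi'|^2\big].
\]

\emph{Suppose $\beta\le1$.} Let $W=t^{b-1}$ with $b\le1$. Then $\dv X=(b+N\kappa)W$. Using $1/c=N+\beta$, we compute
\begin{align*}
W^{-1}P_X(\xi)&=b\xi_0^2-(1-b)\kappa\,\xi_0\,y\cdot\xi'-\kappa|\xi'|^2+c(b+N\kappa)m(\xi)\\
&=(b-\kappa)\xi_0^2-(1-b)\kappa\,\xi_0\,y\cdot\xi'+c(b-\kappa\beta)m(\xi).
\end{align*}
Since $\kappa|y|\le w$ and $|\xi_0||\xi'|\le\xi_0^2+\frac12m(\xi)$, inequality \eqref{alpha} holds with
\[
\alpha_1=b-\kappa-(1-b)w,\qquad \alpha_2=c(b-\kappa\beta)-\tfrac12(1-b)w .
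\]
Both numbers are positive at $b=1$. In case (II) we therefore take $b\in(\beta,1)$ close to $1$. At $b=\beta$, since $\kappa\le w$,
\[
\alpha_1\ge\beta(1-w)-2(1-\beta)w,\qquad \alpha_2\ge c\beta(1-w)-\tfrac12(1-\beta)w .
\]
In case (I) both are positive, because $w<w_*$ means $(1-\beta)w<\tau\beta(1-w)$. We then take $b$ slightly below $\beta$.

\emph{Suppose $\beta>1$.} This occurs only in case (I). Let $W=\psi^{b-1}$ with $\max\{1,\kappa\beta\}<b<\beta$. As above, $P_Y=(1-\kappa)\xi_0^2+c(1-\kappa\beta)m$. By \eqref{product},
\[
W^{-1}P_X(\xi)=(1-\kappa)\xi_0^2+(b-1)\frac{(Y\cdot\xi)^2}{\psi^2}+\alpha_2m(\xi),
\]
where
\[
\alpha_2=c\Big[1-\kappa\beta+(b-1)\frac{t^2-\kappa^2|x|^2}{\psi^2}\Big]\ge c(b-\kappa\beta)>0 .
\]
So \eqref{alpha} holds with $\alpha_1=1-\kappa$.
\end{proof}

\begin{proposition}\label{coneprop}
There are $\eps_1>0$, $C$ and a compact set $S\subset\Gamma_\delta(1)$ with the following property. Let $u$ be an $(F,M)$-solution on $\Gamma_\delta(R)$, with $F\in\cF_{\eps_1}$, $MR\le\eps_1$ and $D(R)\ge1$. Then for $0<r\le\lambda R$,
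\begin{equation}\label{coneest}
\int_r^{2\lambda R}\!\!\int_{|x|<\rho t}t^{b-1}e\,dx\,dt
\le CR^{b-1}\int_{RS}e+C\int_{\lambda r}^Rt^{N+b-1}D(t)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The cutoff.} Let $\chi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ on $[0,\rho]$, with compact support in $[0,1/\delta)$. Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,2]$ and to $1$ on $[4,\infty)$. Fix an integer $\ell\ge3q/(q-2)$ and put
\[
\sigma=\chi(|y|)\,\zeta\Big(\frac\psi{\lambda r}\Big)\Big[1-\zeta\Big(\frac\psi{\lambda R}\Big)\Big],
\qquad \phi=\sigma^\ell,
\]
\[
S=\{z\in\mathcal C:\ 2\lambda\le\psi\le4\lambda,\ |y|\in\supp\chi\}.
\]
By \eqref{psi}, $\sigma$ has compact support in $\Gamma_\delta(R)$, on which $2\lambda r\le t\le R/2$. It equals $1$ on the region of integration on the left of \eqref{coneest}. Its derivatives of order $j\le3$ are bounded by $Ct^{-j}$. Outside $RS$, $\partial\phi$ is a nonnegative combination of $\partial\psi$ and $-\partial|y|$, and the latter occurs only where $|y|\ge\rho$.

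We apply \eqref{identity} to the pair $(\phi X,\ \phi k+\theta X\cdot\partial\phi)$, with a small constant $\theta>0$.

\emph{The left side.} By \eqref{Q} and \eqref{product},
\[
Q(\phi X,\phi k+\theta X\cdot\partial\phi)=\phi\,Q(X,k)+Q'(\partial\phi),
\]
where
\begin{align*}
Q'(n)={}&J_{n,X}(\partial u)-\theta(n\cdot X)m(\partial u)\\
&+(n\cdot X)\Big[(p+1)\theta+(\mu(u)-p-1)\Big(\theta+\frac1{p+1}\Big)\Big]F(u)
\end{align*}
is linear in $n$. The positivity statements in Lemma~\ref{multiplier} hold uniformly on the compact slice $t=1$, and they extend by homogeneity. We can therefore choose first $\theta$, and then $\eps_1\le1$, so small that
\[
Q(X,k)\ge c_1t^{b-1}e\quad\text{for some }c_1>0,
\]
and $Q'(n)\ge0$ for both covectors in Lemma~\ref{multiplier}(ii). Then $Q'(\partial\phi)\ge0$ outside $RS$. On $RS$ we have $|Q'(\partial\phi)|\le CR^{b-1}e$. So the left side of \eqref{identity} is at least
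\begin{equation}\label{left}
c_1\int t^{b-1}\phi\,e-CR^{b-1}\int_{RS}e .
\end{equation}

\emph{The right side.} The function $h$ associated with our pair satisfies
\[
|h|\le Ct^{b-1}\sigma^{\ell-1},\qquad |\Box h|\le Ct^{b-3}\sigma^{\ell-3}.
\]
Moreover,
\[
|g|\,|\phi X\cdot\partial u+hu|
\le CMt^b(1+e^{1/2})\Big(\sigma^\ell e^{1/2}+\sigma^{\ell-1}\frac{|u|}t\Big)
\le CMt^b\Big(\phi e+1+\sigma^{\ell-2}\frac{u^2}{t^2}\Big).
\]
Since $Mt\le\eps_1\le1$ and $D(t)\ge1$ for $t\le R$, the right side of \eqref{identity} is at most
\begin{equation}\label{right}
C\int_{\supp\sigma}t^{b-1}\Big(\eps_1\phi e+D(t)+\sigma^{\ell-3}\frac{u^2}{t^2}\Big),
\end{equation}
with $C$ independent of $\eps_1$. We claim that for every $\vartheta>0$,
\begin{equation}\label{young}
\sigma^{\ell-3}\frac{u^2}{t^2}\le\vartheta\,\phi F(u)+C_\vartheta D(t).
\end{equation}
Let $s=|u|/A(t)$, so that $u^2/t^2=s^2D(t)$. The claim is clear if $s\le1$. If $s\ge1$, then $F(u)\ge\frac12s^qD(t)$ by \eqref{super}. Young's inequality gives
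\[
\sigma^{\ell-3}s^2\le\tfrac\vartheta2\,\sigma^{(\ell-3)q/2}s^q+C_\vartheta ,
\]
and $(\ell-3)q/2\ge\ell$. This proves \eqref{young}.

Insert \eqref{young} into \eqref{right}. For $\vartheta$ and $\eps_1$ small, the terms containing $\phi$ are absorbed by the first term of \eqref{left}, which is finite. Integrating $t^{b-1}D(t)$ in $x$ gives \eqref{coneest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Use case (II), so that $\beta<b<1$. By \eqref{logder}, we can choose $\eps\le\eps_1$ such that $-tD'/D\le N+\frac{b+\beta}2$ for all $F\in\cF_\eps$. Normalize $F$ as in Section~\ref{prelim}, and decrease $R$ so that $MR\le\eps_1$ and $D(R)\ge1$. Then $\int_0^Rt^{N+b-1}D(t)\,dt<\infty$. Apply \eqref{coneest} to $u(z_0-z)$ and let $r\to0$. This gives the theorem with $\nu=1-b$. The normalization changed $F$ only by a bounded function, whose contribution is integrable.
\end{proof}

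From now on we are in case (I). Put
\[
\eta=\frac{\beta-b}2>0,\qquad \Sigma=\{1<t<2,\ |x|<\rho t\}.
\]
Using \eqref{logder}, fix $\eps\le\eps_1$ such that $-tD'/D\ge N+b+\eta$ for all $F\in\cF_\eps$.

\begin{corollary}\label{absorbing}
There is $C_0=C_0(N,p,\delta)$ such that, under the hypotheses of Proposition~\ref{coneprop} with $F\in\cF_\eps$,
\begin{equation}\label{abs}
\frac1{r^{N+1}D(r)}\int_{r\Sigma}e\ \le\ C_0+C_0\Big(\frac rR\Big)^\eta\frac1{R^{N+1}D(R)}\int_{RS}e
\qquad(0<r\le\lambda R).
\end{equation}
\end{corollary}

\begin{proof}
Let $G(t)=t^{N+b}D(t)$. Then $t^\eta G(t)$ is nonincreasing. Hence
\[
\int_{\lambda r}^RG(t)\,\frac{dt}t\le\frac{G(\lambda r)}\eta\le CG(r),\qquad G(r)\ge\Big(\frac Rr\Big)^\eta G(R).
\]
Restrict the left side of \eqref{coneest} to $r\Sigma$ and divide by $G(r)$.
\end{proof}

\section{From space-time bounds to bounds at each time}\label{interior}

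We keep $\delta$, $\eps$ and $C_0$ as in Corollary~\ref{absorbing}. Let $\Omega\subset\R^{1+N}$ be bounded and open, and let $\Lambda>0$. Let $\mathcal V$ be the family of all $(F,1)$-solutions $v$ on $\Omega$ with
\[
F\in\cF_\eps,\qquad F(1)=1,\qquad \int_\Omega e[v]\le\Lambda .
\]
The function $F$ may depend on $v$. Since $A(1)=D(1)=1$, \eqref{logder} gives
\begin{equation}\label{Aunif}
r^{-1/(p-1)}\le A(r)\le r^{-4/(p-1)}\qquad(0<r\le1).
\end{equation}
Also $v^2\le1+2F(v)$, so $\mathcal V$ is bounded in $H^1(\Omega)$. By the trace theorem, for compact $E\subset\Omega$ and $E_t=\{x:(t,x)\in E\}$,
\begin{equation}\label{trace}
\sup_{v\in\mathcal V}\ \sup_t\int_{E_t}v(t,x)^2\,dx<\infty .
\end{equation}

\begin{proposition}\label{intprop}
For every compact $E\subset\Omega$ there is $C=C(N,p,\delta,\Omega,E,\Lambda)$ such that every $v\in\mathcal V$ satisfies
\[
\int_{E_t}\big(v^2+|\partial v|^2\big)(t,x)\,dx\le C\qquad\text{for almost every }t .
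\]
\end{proposition}

\begin{proof}
All constants and radii below are uniform over $v\in\mathcal V$. We write $\mathbb B_r(z)$ for the Euclidean ball in space-time, and $\mathbb B_r=\mathbb B_r(0)$.

\medskip\noindent
\textbf{Step 1.} \emph{For every compact $E\subset\Omega$ and every $\vartheta>0$ there is $r_1>0$ such that}
\begin{equation}\label{small}
\int_{\mathbb B_r(z)}|\partial v|^2\le\vartheta^2r^{N+1}D(r)\qquad(z\in E,\ r\le r_1).
\end{equation}

Let $E'\subset\Omega$ be a compact neighbourhood of $E$, and fix a boost $L$. For $z\in E'$ consider
\[
\tilde v(z')=v\big(z+L(z'-(3r,0))\big).
\]
We can choose $R\le1$, depending on $L$ but not on $z$ or $v$, so that for all $r\le\lambda R/2$ the function $\tilde v$ is an $(F,C_L)$-solution on $\Gamma_\delta(R)$, with $C_LR\le\eps_1$. We have $D(R)\ge1$ and $\int_{RS}e[\tilde v]\le C_L'\Lambda$.

Apply \eqref{abs} to $\tilde v$ at radius $2r$. Its right side is at most $2C_0$ once $r$ is below some $r_L>0$, which is uniform in $z$ and $v$. Since $\mathbb B_r((3r,0))\subset2r\Sigma$, $\det L=1$ and $D(2r)\le D(r)$, we obtain
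\begin{equation}\label{boosted}
\int_{z+L\mathbb B_r}|L^{T}\partial v|^2\le2^{N+2}C_0\,r^{N+1}D(r)\qquad(z\in E',\ r\le r_L).
\end{equation}
The constant here does not depend on $L$; only the range of $r$ does.

Now let $|\omega|=1$ and $\gamma\ge1$. Let $L$ be the boost with $L(1,\pm\omega)=\gamma^{\pm1}(1,\pm\omega)$ which is the identity on the orthogonal complement of these two vectors. Then
\[
|L^T\partial v|^2\ge\tfrac12\gamma^2(v_t+\omega\cdot\nabla v)^2 .
\]
The ellipsoid $L\mathbb B_r$ has semi-axes $\gamma r,\,r/\gamma,\,r,\dots,r$. It contains a centred box with one side of length $r/(\gamma\sqrt{N+1})$ and $N$ sides of length $r/\sqrt{N+1}$. Tiling by such boxes, we cover $\mathbb B_r(z)$ by at most $C_N\gamma$ translates of $L\mathbb B_r$, with centres within $2r$ of $z$. For $z\in E$ and small $r$, these centres lie in $E'$. Summing \eqref{boosted} gives
\[
\int_{\mathbb B_r(z)}(v_t+\omega\cdot\nabla v)^2\le\frac{C_NC_0}{\gamma}\,r^{N+1}D(r).
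\]
Sum this over the $2N$ signed coordinate directions $\omega$. The integrands add up to $2Nv_t^2+2|\nabla v|^2$. Choosing first $\gamma$ large and then $r_1$ small proves \eqref{small}.

\medskip\noindent
\textbf{Step 2.} \emph{For every compact $E\subset\Omega$ and every $\vartheta>0$ there is $r_2\in(0,1)$ such that}
\begin{equation}\label{mean}
\avg_{B(x,r)}|v(t,\cdot)|\le\vartheta A(r)\qquad((t,x)\in E,\ r\le r_2).
\end{equation}

Apply Step 1 with a number $\vartheta'$. Let $a(r)$ be the mean of $|v|$ over the cylinder $(t-r,t+r)\times B(x,r)$. For $r\le r_1/2$, \eqref{small} and the Cauchy--Schwarz inequality bound the mean of $|\partial v|$ over this cylinder by $C\vartheta'A(r)/r$. For $r\le r_1/4$, integration in $t$ and the Poincar\'e inequality give, respectively,
\[
\Big|\avg_{B(x,r)}|v(t,\cdot)|-a(r)\Big|\le C\vartheta'A(r),\qquad |a(r)-a(2r)|\le C\vartheta'A(r).
\]
Iterate the second inequality until the radius lies in $(r_1/4,r_1/2]$. At that radius $a$ is bounded, because $\mathcal V$ is bounded in $L^2(\Omega)$. By \eqref{logder}, $A(2^jr)\le2^{-j/(p-1)}A(r)$, so the errors sum geometrically. Thus
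\[
\avg_{B(x,r)}|v(t,\cdot)|\le C(N,p)\,\vartheta'A(r)+C(r_1,\Lambda,\Omega).
\]
Choose $\vartheta'$ with $C(N,p)\vartheta'\le\vartheta/2$. By \eqref{Aunif}, the last term is at most $\vartheta A(r)/2$ for small $r$.

\medskip\noindent
\textbf{Step 3.} \emph{Let $\phi\in C_c^\infty(\Omega)$ with $0\le\phi\le1$. Then for almost every $t$,}
\begin{equation}\label{potential}
\int\phi^2F(v)\,dx\le\frac14\int\phi^2|\nabla v|^2\,dx+C .
\end{equation}

Fix $t$ such that $V=(\phi v)(t,\cdot)\in H^1(\R^N)$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla V|$. The Poincar\'e inequality on dyadic balls gives, for almost every $x$ and all $r>0$,
\begin{equation}\label{hedberg}
|V(x)|\le\avg_{B(x,r)}|V|+C_Nr\,\mathcal M(x).
\end{equation}
Let $0<\vartheta<\frac12$, and take $r_2$ from Step 2 for the set $\supp\phi$. Consider a point $(t,x)\in\supp\phi$ where \eqref{hedberg} holds.

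If $|v(t,x)|\le2\vartheta A(r_2)$, then $F(v)\le2D(r_2)$, which is bounded by \eqref{Aunif}.

Otherwise, define $r<r_2$ by $|v(t,x)|=2\vartheta A(r)$. By \eqref{mean}, the mean in \eqref{hedberg} is at most $\frac12(\phi(t,x)+r\|\nabla\phi\|_\infty)|v(t,x)|$. Hence, at $(t,x)$,
\[
\frac{\phi|v|}r\le2C_N\mathcal M+\|\nabla\phi\|_\infty|v| .
\]
On the other hand, by \eqref{super},
\[
F(v)\le2F(2\vartheta A(r))\le2(2\vartheta)^qD(r)=2(2\vartheta)^{q-2}\frac{v^2}{r^2}.
\]

Combining the two cases, we have almost everywhere on the slice of $\supp\phi$
\[
\phi^2F(v)\le C(N,p)\,\vartheta^{q-2}\mathcal M^2+C(1+v^2).
\]
Integrate over this slice. The maximal theorem gives
\[
\int\mathcal M^2\,dx\le C_N\int\big(\phi^2|\nabla v|^2+|\nabla\phi|^2v^2\big)dx .
\]
The terms with $v^2$ are bounded by \eqref{trace}. Choosing $\vartheta=\vartheta(N,p)$ small proves \eqref{potential}.

\medskip\noindent
\textbf{Step 4.} Take $\phi$ as in Step 3 with $\phi=1$ on $E$, and put
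\[
\mathcal E(t)=\int\phi^2\big(\tfrac12|\partial v|^2-F(v)\big)dx .
\]
By \eqref{balance} with $j=0$, in distributions,
\[
\mathcal E'(t)=\int\Big[(\phi^2)_t\big(\tfrac12|\partial v|^2-F(v)\big)-v_t\nabla v\cdot\nabla(\phi^2)+\phi^2gv_t\Big]dx .
\]
Therefore $\|\mathcal E'\|_{L^1(\R)}\le C_\phi(\Lambda+|\Omega|)$. Since $\mathcal E$ has compact support, $\|\mathcal E\|_{L^\infty}$ obeys the same bound. By \eqref{potential},
\[
\frac14\int\phi^2|\partial v|^2dx\le\mathcal E(t)+C
\]
for almost every $t$. Together with \eqref{trace}, this proves the proposition.
\end{proof}

\section{The blow-up rate}

\subsection{Proof of Theorem \ref{main}}

Normalize so that $F\in\cF_\eps$, with $\eps$ as in Corollary~\ref{absorbing}. The function $\tilde u(z)=u(z_0-Lz)$ is an $(F,C_LM)$-solution on $\Gamma_\delta(R)$. Decrease $R$ so that $C_LMR\le\eps_1$ and $D(R)\ge1$. Since $RS$ is a compact subset of $\Gamma_\delta(R)$, the integral $\int_{RS}e[\tilde u]$ is finite. By \eqref{abs},
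\begin{equation}\label{avgfinal}
\int_{r\Sigma}e[\tilde u]\le2C_0\,r^{N+1}D(r)\qquad\text{for all small }r .
\end{equation}

The compact set $E_0=\{1\}\times\overline{B(0,1)}$ lies in $\{t>0,\ |x|\le t\}$. This cone is preserved by $L^{-1}$. Since $\rho>1$, it is contained in the open cone $\{|x|<\rho t\}=\bigcup_{s>0}s\Sigma$. So $E_0$ has a bounded open neighbourhood $\Omega$ such that $L^{-1}\Omega$ is covered by finitely many sets $s_i\Sigma$. The set $\Omega$ and the numbers $s_i$ depend only on $N,p,\delta,L$.

Put $v_r(z)=u(z_0-rz)/A(r)$. By \eqref{scale}, $v_r$ is an $(F_r,1)$-solution on $\Omega$ for small $r$, with $F_r\in\cF_\eps$ and $F_r(1)=1$. By \eqref{avgfinal} at the radii $s_ir$ and by \eqref{logder},
\[
\int_\Omega e[v_r]\le\Lambda(N,p,\delta,L).
\]
Apply Proposition~\ref{intprop} to a compact neighbourhood of $E_0$ in $\Omega$. By continuity in time, the resulting bound holds at $t=1$. Therefore
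\[
\cN_{z_0}(r)=\int_{B(0,1)}\big(v_r^2+|\partial v_r|^2\big)(1,x)\,dx\le K(N,p,\delta,L)
\]
for all $r$ below some $r_*>0$. \qed

\medskip
The proof shows that $r_*$ depends only on $N,p,\delta,L,f,M,R$ and on an upper bound for $\int_{RS}e[\tilde u]$. The reduced value of $R$ does not depend on $u$.

\subsection{Proof of Corollary \ref{cor}}

Part (a) is Theorem~\ref{main} with $L=\mathrm{Id}$, since $\delta_*=1$ for $p\le p_c$.

For (b), take $\delta=d/2$, and let $L$ be the boost which maps $\{t>0\}$ onto $\{t>a\cdot x\}$. By compactness and homogeneity, $t-a\cdot x\ge c_2|(t,x)|$ on $L\{t\ge\delta|x|\}$, for some $c_2>0$. For small $(t,x)\ne0$ in this cone,
\[
T(x_0-x)-\big(T(x_0)-t\big)\ge t-a\cdot x-o(|x|)>0 .
\]
So $u$ is defined on $z_0-L\Gamma_\delta(R)$ for small $R$, and Theorem~\ref{main} applies. By rotation invariance, the constant depends on $a$ only through $|a|$.

At a local minimum of $T$ we take $a=0$. At a non-characteristic point with slope $\delta_0$, we have $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$. If $T$ is differentiable there, then $|\nabla T(x_0)|\le\delta_0<1$, and we take $a=\nabla T(x_0)$. By Rademacher's theorem, $T$ is differentiable almost everywhere.

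For (c), take $\delta=d/2$, $L=\mathrm{Id}$ and the vertices $(\bar T,x)$. Since $F$ has subcritical growth, the Sobolev inequality and the hypothesis bound the integral of $e$ over $(\bar T,x)-RS$ uniformly in $x$. Hence $r_*$ can be chosen independent of $x$. \qed

\subsection{The matching lower bound}\label{lower}

For completeness, we check that the standard argument \cite[Lemma 3.1]{MZ3} applies under (H1) and (H2). Here we work in the Cauchy framework of \cite{HZ2}. That is, $g=g(u,\partial u)$, and the equation is assumed to be locally well posed in $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$, with finite speed of propagation and with an existence time controlled by the norm of the data. The upper bounds above did not use this assumption.

Let $\{t<T(x)\}$ be the maximal influence domain, let $x_0$ be non-characteristic, and let $z_0=(T(x_0),x_0)$. We claim that
\[
\liminf_{r\to0}\cN_{z_0}(r)\ge\eps_0(N,p)>0 .
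\]
Normalize $F$ with an $\eps=\eps(N,p)$ such that $p+\eps<p_S$. Then $F_r(s)\le2(|s|^{p+1-\eps}+|s|^{p+1+\eps})$.

Suppose that $\cN_{z_0}(r)<\eps_0$. The Cauchy data at $t=0$ of $u(T(x_0)-r+rt,x_0+rx)/A(r)$ then have squared $H^1\times L^2$ norm less than $\eps_0$ on some ball $B(0,\rho')$ with $1<\rho'<2$. Extend them to data of period $10$ in each variable, with squared norm at most $C_N\eps_0$ on the torus. Let $v$ be the corresponding periodic solution of the rescaled equation, and let $n(t)$ be its squared $H^1\times L^2$ norm on the torus.

By the Sobolev inequality, there is $n_0(N,p)>0$ such that, as long as $n\le n_0$, the quantity $\mathcal H=\frac12n-\int F_r(v)\,dx$ satisfies
\[
\tfrac14n\le\mathcal H\le\tfrac12n,\qquad \mathcal H'\le C(n+Mr).
\]
If $\eps_0$ and $r$ are small, Gronwall's inequality keeps $n<n_0$ up to time $2$, so $v$ exists on $[0,2]$. By finite speed of propagation, $v$ extends the rescaled $u$ to the cone $\{0\le t<\rho'-|x|\}$. This cone contains the point $(1,0)$, contradicting the definition of $T(x_0)$.

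Thus, in this framework, blow-up has exactly the ODE rate at every blow-up point covered by Theorem~\ref{main}.

\end{document}
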